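\documentclass[a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{metatheorem}{Meta Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand\rr{\mathbb{R}}
\newcommand\cc{\mathbb{C}}
\newcommand\zz{\mathbb{Z}}
\newcommand\dd{\mathbb{D}}
\newcommand\sB{\mathcal{B}}
\newcommand\sE{\mathcal{E}}
\newcommand\sF{\mathcal{F}}
\newcommand\sT{\mathcal{T}}
\newcommand\sV{\mathcal{V}}
\newcommand\tX{\widetilde X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}

\title[Orderable quotients and regular functions]{Orderable quotients of fundamental groups and regular functions on quasi-projective surfaces}
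\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study actions of fundamental groups of smooth quasi-projective varieties on the real line. We show that if the fundamental group of a smooth quasi-projective surface acts nontrivially by increasing homeomorphisms, then either the first Betti number is positive or the surface carries two algebraically independent regular functions. Both alternatives are needed. Nothing is assumed about the regularity of the action or about its monodromy at infinity.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected smooth complex quasi-projective variety. Hodge theory restricts $\pi_1(X)$ through the representation varieties $\mathbf{R}(X,n)=\operatorname{Hom}(\pi_1(X),GL(n,\cc))$ and their cohomology jump loci $\sV^i_r(X,n)$. For $n=1$ these loci are finite unions of torsion translates of subtori, and in degree one their positive dimensional components come from maps to curves \cite{a}, \cite{bw}. For general $n$ and compact $X$, Goldman and Millson \cite{gm} described $\mathbf{R}(X,n)$ near a semisimple point, and Wang \cite{w} did the same for the jump loci. Wang's aim was to find new conditions on fundamental groups of K\"ahler manifolds and on their representations, and he left the noncompact case aside.

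We pursue that aim for noncompact $X$, with $GL(n,\cc)$ replaced by the group $\Homeo_+(\rr)$ of increasing homeomorphisms of the line. The countable subgroups of $\Homeo_+(\rr)$ are exactly the countable left-orderable groups, and they need not have any nontrivial linear representation. Algebraic geometry provides three kinds of examples. First, a positive dimensional $\mathbf{R}(X,1)$ gives an action by translations. Second, every finitely generated left-orderable group is a quotient of the fundamental group of a curve, and one can pull back along a map to that curve. Third, the fundamental group of the punctured cone $\{x^2+y^3+z^7=0\}\setminus\{0\}$ is perfect and embeds in the universal cover of $PSL(2,\rr)$, so it acts on the line \cite{mi}, \cite{be}. The third example is invisible in $\mathbf{R}(X,1)$. Our main result says that on a surface such examples force the existence of regular functions.

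\begin{theorem}\label{thm1}
Let $X$ be a smooth quasi-projective surface, and let $G$ be a nontrivial left-orderable quotient of $\pi_1(X)$. Then at least one of the following holds.
\begin{enumerate}
\item $G$ surjects onto $\zz$.
\item $b_1(X)>0$, and there is a holomorphic map of $X$ onto a hyperbolic orbifold curve $\dd/Q$ of finite area which induces a surjection $\pi_1(X)\to Q$.
\item $X$ carries two algebraically independent regular functions.
\end{enumerate}
In particular, if $b_1(X)=0$ then (3) holds.
\end{theorem}

None of the cases can be omitted, as one sees from an abelian surface, from the product of $\mathbb{P}^1$ with a projective curve of large genus, and from the cone above. In case (2), the locus $\sV^1_1(X',1)$ has positive dimension for some finite cover $X'$ of $X$. If $X=Y\setminus D$ with $Y$ smooth projective and $D$ a divisor, then (3) means that $D$ is big. Cutting by hyperplanes, we obtain a statement in every dimension.

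\begin{cor}\label{cor1}
Let $X'$ be an irreducible quasi-projective variety which is proper over a point or over a curve. Let $X\subset X'$ be a smooth Zariski open subset whose complement has codimension at least two. Then $\pi_1(X)$ has a nontrivial homomorphism to $\Homeo_+(\rr)$ if and only if $b_1(X)>0$.
\end{cor}

The role of a harmonic metric will be played by an equivariant family of measures on the line, parametrized by the universal cover of $X$. The proof follows this principle.

\begin{metatheorem}
Unless the divisor at infinity is big, an action of $\pi_1(X)$ on the line degenerates to a nontrivial action which carries a pluriharmonic family of measures. After a second degeneration, the family depends on at most one complex variable.
\end{metatheorem}

Several ingredients come from earlier work. Harmonic families of transverse measures are due to Garnett \cite{ga}. Thurston used their distribution functions as coordinates on flat circle bundles, see \cite{amn}. Deroin, Kleptsyn, Navas and Parwani \cite{dknp} constructed harmonic actions on the line for finitely supported random walks, and our identity (\ref{energy}) is a continuous relative of their conservation law. Identity (\ref{bochner}) takes the place of the Bochner formula of Siu \cite{siu}. Our use of a one dimensional leaf space is in the spirit of Delzant and Gromov \cite{dg}. The closest published statements we know are the classification of rank two representations by Corlette and Simpson \cite{cs}, and the non-orderability of higher rank lattices due to Witte Morris \cite{wi} and to Deroin and Hurtado \cite{dh}.

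The main difficulty is at infinity. Brownian motion winds around $D$ so fast that the winding has no first moment, and the third example shows that this can change the answer. We bound the effect of the winding by the square root of the volume of a K\"ahler metric with prescribed behavior at infinity. When $D$ is not big, this volume can be made arbitrarily large, and the effect becomes negligible in comparison with the volume itself.

Section 2 introduces measured actions. Sections 3 and 4 prove the two halves of the principle and deduce Theorem \ref{thm1}. The last section contains applications and a conjecture.

We use the following conventions. We write $\Gamma=\pi_1(X)$, and we fix a point $o$ in the universal cover $\tX$ and a finite symmetric generating set $S\ni 1$ of $\Gamma$, with word length $|\gamma|$. Invariant forms on $\tX$ are identified with forms on $X$. We put $d^c=i(\bar\partial-\partial)$. For a K\"ahler form $\omega$, the Laplacian $\Delta u$ is the trace of $dd^cu$, and $dV=\omega^2/2$. Thus $(dd^cu)^2=((\Delta u)^2-|dd^cu|^2)\,dV$.

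\section{Measured actions and their limits}
In this section $X$ is any connected K\"ahler surface with finitely generated fundamental group. The letter $\sB$ denotes a compact convex subset of $C^\infty(\tX)$ consisting of positive functions with value $1$ at $o$. The positive pluriharmonic functions with value $1$ at $o$ form such a set.

\begin{defn}
A \textbf{measured action} with densities in $\sB$ consists of
\begin{enumerate}
\item an action of $\Gamma$ by increasing homeomorphisms on an open interval $I\subset\rr$, without global fixed point,
\item a measurable map $t\mapsto h_t$ from $I$ to $\sB$ such that the measures $\mu_x=h_t(x)\,dt$ satisfy $\gamma_*\mu_x=\mu_{\gamma x}$ for all $\gamma\in\Gamma$ and $x\in\tX$.
\end{enumerate}
It is \textbf{pluriharmonic} if almost every $h_t$ is pluriharmonic.
\end{defn}

Put $H_{ab}=\int_a^bh_t\,dt$. Condition (2) says that $H_{\gamma a,\gamma b}(\gamma x)=H_{ab}(x)$. In particular $\gamma b-\gamma a=H_{ab}(\gamma^{-1}o)$, so $\gamma$ is bi-Lipschitz with a constant depending only on $\gamma$ and $\sB$. An increasing affine change of coordinate on $I$ gives another measured action with the same densities.

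The map $\sigma(t)=\max_{s\in S}st$ is a bi-Lipschitz homeomorphism of $I$ with inverse $\min_{s\in S}st$, and $\sigma(t)>t$. For any $t_0\in I$, the \textbf{cells} $J_k=[\sigma^kt_0,\sigma^{k+1}t_0]$, $k\in\zz$, cover $I$. Let $m_k$ be the length of $J_k$. Then $m_{k+1}/m_k$ is bounded above and below in terms of $\sB$, and
\begin{equation}\label{cells}
\sigma^{-|\gamma|}t\le\gamma t\le\sigma^{|\gamma|}t.
\end{equation}

\begin{lemma}\label{limit}
Take a sequence of measured actions with densities in $\sB$. Choose a cell in each, and normalize it to be $[0,1]$ by an affine change of coordinate. Then a subsequence converges to a measured action with densities in $\sB$, in the sense that the cells converge, and the maps $\gamma$ and $(a,b)\mapsto H_{ab}$ converge locally uniformly. If all the actions are pluriharmonic, or factor through a quotient $G$ of $\Gamma$, then so does the limit.
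\end{lemma}
\begin{proof}
After passing to a subsequence, the $k$-th cell from the chosen one converges to an interval of positive length, for every $k$. Let $I$ be the union of these intervals. The maps $\gamma$ are uniformly bi-Lipschitz and satisfy (\ref{cells}), and $H_{ab}/(b-a)\in\sB$. So the Arzel\`a--Ascoli theorem gives limits on $I$. The limit of $\sigma$ has no fixed point. The limit of $b\mapsto H_{0b}$ has its difference quotients in $\sB$, so it is the integral of a measurable map to $\sB$. All the identities pass to the limit.
\end{proof}

When $\alpha=\inf I$ is finite, we define the \textbf{distribution functions} $u_t=H_{\alpha t}$. They satisfy $u_{\gamma t}(\gamma x)=u_t(x)$. In the next statement, norms are taken in any fixed metric.

\begin{prop}\label{coercive}
Suppose that no pluriharmonic measured action factors through $G$. Given $\sB$, there are a compact set $K\subset\tX$ and a constant $M$ such that
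$$\sum_k m_k^3\le M\int_0^1\int_K|dd^cu_t|^2\,dV\,dt$$
for every measured action on $(0,1)$ which has densities in $\sB$ and factors through $G$.
\end{prop}
\begin{proof}
Let $K_j$ be an exhaustion of $\tX$ by compact sets. Suppose that for every $j$ some action violates the inequality with $K=K_j$ and $M=j(2j+1)$. Then for some $k$,
$$\sum_{|l-k|\le j}\int_{J_l}\int_{K_j}|dd^cu_t|^2\,dV\,dt<m_k^3/j.$$
Normalize $J_k$ to be $[0,1]$. The left side becomes less than $1/j$. Since $H_{ab}=u_b-u_a$, the limit given by Lemma \ref{limit} is pluriharmonic, a contradiction.
\end{proof}

We will use two differential identities. All the integrals in them are $\Gamma$-invariant.

\begin{lemma}\label{identities}
Suppose that $\inf I$ is finite, and let $\phi$ be a smooth function on $[0,\infty)$. If $\mu_x(I)$ is a finite constant, or if $\mu_x(I)=\infty$ and $\phi$ has compact support, then
\begin{equation}\label{energy}
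\dv\int_I\phi(u_t)\,\nabla u_t\,h_t\,dt=\int_I\Big(\tfrac12\phi'(u_t)|du_t|^2+\phi(u_t)\Delta u_t\Big)h_t\,dt.
\end{equation}
If $\mu_x(I)$ is a finite constant, then also
\begin{equation}\label{bochner}
3\int_Ih_t\,(dd^cu_t)^2\,dt=4\,d\int_Ih_t\,d^cu_t\wedge dd^cu_t\,dt+dd^c\int_Ih_t\,du_t\wedge d^cu_t\,dt.
\end{equation}
\end{lemma}
\begin{proof}
We drop the subscript $t$ and denote $\partial/\partial t$ by a dot, so that $h=\dot u$. The hypotheses kill all boundary terms when we integrate by parts in $t$. On the left of (\ref{energy}), the derivative of $h$ contributes
$$\int\phi(u)\langle\nabla u,\nabla\dot u\rangle\,dt=-\tfrac12\int\phi'(u)|du|^2h\,dt,$$
and (\ref{energy}) follows.

Now put $E=du\wedge d^cu$, $A=\int h\,(dd^cu)^2\,dt$ and $Z=\int\dot E\wedge dd^cu\,dt$. The $(1,1)$-part of $d\dot u\wedge d^cu$ is $\frac12\dot E$. Hence
$$d\int h\,d^cu\wedge dd^cu\,dt=\tfrac12Z+A.$$
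The Leibniz rule gives $dd^c(\dot uE)=dd^c\dot u\wedge E-\dot E\wedge dd^cu-\dot u\,(dd^cu)^2$. Therefore $dd^c\int hE\,dt=-2Z-A$. Eliminating $Z$ proves (\ref{bochner}).
\end{proof}

\section{Existence of pluriharmonic measured actions}
From now on $X=Y\setminus D$, where $Y$ is a smooth projective surface and $D=\sum D_i$ is a simple normal crossing divisor, possibly empty. The goal of this section is the following.

\begin{theorem}\label{thm2}
Suppose that $D$ is not big. Then every nontrivial left-orderable quotient $G$ of $\Gamma$ admits a pluriharmonic measured action which factors through it.
\end{theorem}

We first recall the geometry at infinity. Let $s_i$ be a section defining $D_i$, and choose Hermitian metrics so that $r_i=-\log|s_i|^2\ge1$. Put $r=1+\sum r_i$. For a large enough K\"ahler form $\omega_Y$ on $Y$,
$$\omega_P=\omega_Y-\sum dd^c\log r_i$$
is a complete K\"ahler form on $X$ of Poincar\'e type \cite{cg}, \cite{k}. Every point is the center of a \emph{chart}, by which we mean a locally biholomorphic map from the unit ball of $\cc^2$. On the charts, $\omega_P$ is uniformly equivalent to the Euclidean form and has uniformly bounded derivatives of each order, and $r$ varies by a bounded factor. Moreover
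\begin{equation}\label{volume}
\vol\{r>R\}\le C/R,\qquad |d\log r|+|dd^c\log r|\le C,
\end{equation}
and $|d\log r_i|$ is bounded below near $D_i$. So there are cutoff functions $\chi_R$, equal to $1$ on $\{r\le R\}$ and to $0$ on $\{r\ge2R\}$, with $|d\chi_R|+|dd^c\chi_R|\le C$. They show that Stokes' formula holds on $X$ for bounded forms with bounded differential, and that subharmonic functions on $X$ which are bounded above are constant.

The real oriented blowup of $Y$ along the $D_i$ is a compact manifold with corners whose interior is $X$. Fix a Riemannian metric on it, and let $\ell(x)$ be the corresponding distance from $x\in\tX$ to $o$. Then $1+\ell(\gamma o)$ is comparable to $1+|\gamma|$, and $|d\ell|\le Cr$ with respect to $\omega_P$. Fix a measurable fundamental domain $\sF\subset\tX$ on which $\ell$ is bounded. The $\omega_P$-distance from $o$ to $x\in\sF$ is at most $C+C\log r(x)$. Finally, fix a smooth function $q\ge0$ with compact support on the universal cover of the blowup, such that $\sum_\gamma q\circ\gamma^{-1}=1$. We have $|dq|\le Cr$ and $|dd^cq|\le Cr^2$.

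\begin{lemma}\label{metrics}
If $D$ is not big, there are K\"ahler forms $\omega_n$ on $X$, constants $c_n\ge1$ and compact sets $K_n\subset X$ with the following properties.
\begin{enumerate}
\item $\omega_n/c_n$ converges smoothly on compact sets to a K\"ahler form.
\item Outside $K_n$ we have $\frac12\omega_P\le\omega_n\le2\omega_P$. In the charts centered there, $\omega_n$ has bounded derivatives of each order, and its first derivatives are bounded independently of $n$.
\item The volumes $V_n=\int_X\omega_n^2/2$ tend to infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(\sum|a_i|D_i)^2\ge(\sum a_iD_i)^2$, and an effective divisor of positive square is big. So the matrix $(D_i\cdot D_j)$ is negative semidefinite. If it is singular, its kernel contains a nonzero vector $(a_i)$ with all $a_i\ge0$, and the support of $\sum a_iD_i$ is a union of connected components of $D$. In this case put $\omega_0=0$ and $c_n=1$. If it is definite, put $\omega_0=\omega_Y$ and $c_n=n$. Then there are unique $a_i$ such that $\omega_Y+\sum a_i\,dd^cr_i$ has degree zero on every $D_j$, and they are positive. In both cases
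$$\theta=\omega_0+\sum a_i\,dd^cr_i$$
extends to a smooth closed form on $Y$, of degree zero on every $D_j$. It satisfies $\int_Y\theta\wedge\omega_Y>0$ and $\int_Y\theta^2=\int_Y\theta\wedge\omega_0\ge0$.

We claim that there is a function $\varphi$ on $X$, bounded with all its derivatives in the charts, such that $\theta+dd^c\varphi$ has arbitrarily small $C^1$-norm in the charts near $D$. Choose $\varphi_i$ on $D_i$ with $dd^c\varphi_i=-\theta|_{D_i}$. For a node $p\in D_i\cap D_j$ with $i<j$, let $\beta_p$ be a smooth function supported near $p$ and equal to $\varphi_i(p)-\varphi_j(p)$ on a smaller neighborhood. After we subtract $\beta_p$ from $\varphi_i$ for every such $p$, the functions on the components agree at the nodes. Thus they extend to a smooth function $\varphi_0$ on $Y$. Let $\xi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put
$$\varphi=\varphi_0+\sum_p\beta_p\,\xi\big(\tau\log(r_i/r_j)\big),\qquad\tau>0.$$
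Near each point of $D$, the form $\theta+dd^c\varphi$ is the sum of a term of $C^1$-norm $O(\tau)$ and a smooth form whose pullback to each $D_i$ vanishes. A smooth form of this kind tends to zero at $D$, with all derivatives, in the charts. This proves the claim.

Choose $\varphi$ so that the above norm is much smaller than $1/n$, and put $\psi=\varphi+\sum a_ir_i$. Let $\kappa$ be a smooth convex function with $\kappa=0$ on $(-\infty,0]$ and $\kappa'=1$ on $[1,\infty)$. For $R$ large depending on $n$, define
\begin{align*}
\omega_n&=\omega_P+n\big(\omega_0+dd^c\kappa(\psi-R)\big)\\
&=\omega_P+n\big((1-\kappa')\omega_0+\kappa'(\theta+dd^c\varphi)+\kappa''\,d\psi\wedge d^c\psi\big).
\end{align*}
The set $\{\psi\ge R\}$ lies as close to $D$ as we like, and $\{R\le\psi\le R+1\}$ is compact. So $\omega_n$ is K\"ahler and satisfies (1) and (2). It differs from $\omega_Y+n\theta$ by the differential of a bounded form, and this differential is bounded. Hence $2V_n=\int_Y(\omega_Y+n\theta)^2$, which proves (3).
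\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume that the conclusion fails. We will show that the volumes $V_n$ are bounded. We work with the metric $\omega_n$ and a parameter $0<\epsilon\le1/c_n$, which will tend to zero while $n$ is fixed. Constants $C,c>0$ are independent of $n$ and $\epsilon$. Constants $C_n$ are independent of $\epsilon$.

\emph{Step 1: an almost harmonic measured action.}
Fix a left-invariant order on $G$. For $g\in G$ let $q_g=\sum_{\gamma\mapsto g}q\circ\gamma^{-1}$, and let
$$p_g=\epsilon\int_0^\infty e^{-\epsilon s}e^{s\Delta}q_g\,ds.$$
This is a positive smooth function on $\tX$ with $\Delta p_g=\epsilon(p_g-q_g)$ and $p_{\gamma g}(\gamma x)=p_g(x)$. The metric is complete with bounded curvature, so the heat semigroup preserves constants, and $\sum_gp_g=1$.

Let $I_g\subset(0,1)$ be the open interval of length $p_g(o)$ with left endpoint $\sum_{g'<g}p_{g'}(o)$. These intervals are disjoint, and their union has full measure. Let $\gamma$ map $I_g$ onto $I_{\gamma g}$ by the increasing affine map. This extends to an action on $(0,1)$ which factors through $G$. It has no global fixed point, since it permutes the $I_g$ transitively. Put $h_t=p_g/p_g(o)$ for $t\in I_g$.

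These densities lie in a set $\sB$ independent of $n$ and $\epsilon$. Indeed, in the metric $\omega_n/c_n$ the equation reads $\Delta p_g=\epsilon'(p_g-q_g)$ with $\epsilon'=c_n\epsilon\le1$. On a given compact set only finitely many $q_g$ are not identically zero. For those, comparison with a Dirichlet problem on a larger domain gives $p_g\ge c\epsilon'$. So Lemma \ref{metrics}(1), Harnack's inequality and the Schauder estimates bound $\log h_t$ and its derivatives on compact sets.

We have obtained a measured action with $\mu_x(I)=1$. Its distribution functions satisfy
\begin{equation}\label{laplace}
0\le u_t\le1,\qquad u_t(o)=t,\qquad\Delta u_t=\epsilon(u_t-v_t),\quad\text{where }v_t=\sum_g\frac{|I_g\cap(0,t)|}{|I_g|}\,q_g.
\end{equation}
In particular $|\Delta u_t|\le\epsilon$ and $|du_t|\le C_n$.

\emph{Step 2: the cells are small.}
Let $N=\int_0^1h_t|dd^cu_t|^2dt$. Multiply (\ref{bochner}) by $\chi_R^2$ and integrate over $X$. For large $R$ this gives
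$$\int_X\chi_R^2N\,dV\le\epsilon^2V_n+C_n\int_{r\ge R}(\chi_R\sqrt N+1)\,dV.$$
By the Cauchy--Schwarz inequality and (\ref{volume}), letting $R\to\infty$ yields $\int_XN\,dV\le\epsilon^2V_n$. The $L^2$-norm of a $2$-form on a complex surface does not change when the metric is scaled. So Lemma \ref{metrics}(1) and Proposition \ref{coercive} imply
$$\sum_km_k^3\le\delta^2,\qquad\text{where }\delta=C\epsilon\sqrt{V_n}.$$
We take $\epsilon$ so small that $\epsilon\le\delta^{2/3}\le1$. By (\ref{cells}) and H\"older's inequality,
\begin{equation}\label{holder}
|\gamma t-t|\le(2|\gamma|\delta)^{2/3}.
\end{equation}

\emph{Step 3: the distribution functions vary slowly.}
We claim that for all $t$ and all $x\in\tX$,
\begin{equation}\label{oscillation}
|u_t(x)-t|\le\delta^{2/3}\big(C\ell(x)^{2/3}+Cr(x)^{2/3}+C_n\big).
\end{equation}
The function $(1+\ell)^{2/3}$ oscillates by at most $Cr^{2/3}$ on each chart. Averaging it over small balls in the tangent spaces, by means of the exponential map of $\omega_P$, gives a smooth function $f$ with
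$$|f-(1+\ell)^{2/3}|+|dd^cf|_{\omega_P}\le Cr^{2/3}.$$
Put $w=1+\sum r_i^{2/3}$. We have
$$dd^cr_i^{2/3}=\tfrac23r_i^{-1/3}dd^cr_i-\tfrac29r_i^{2/3}\,d\log r_i\wedge d^c\log r_i,$$
so $\Delta w\le-cw$ outside $K_n$, after enlarging $K_n$. Hence for some $A$ independent of $n$, the function $f+Aw$ is at least $(1+\ell)^{2/3}$, and its Laplacian is at most $-1$ over $X\setminus K_n$. Over $K_n$ its Laplacian is at most $C_n$.

Let $B$ be a coordinate ball of small radius $\varrho$ around $o$. Add to $f+Aw$ the Green potential, on the complement of the image of $\bar B$ in $X$, of a suitable nonnegative function with compact support. This potential is bounded. We obtain a proper function $\Phi$ on $\tX\setminus\Gamma B$ with
$$\Delta\Phi\le-1,\qquad(1+\ell)^{2/3}\le\Phi\le C\ell^{2/3}+Cr^{2/3}+C_{n,\varrho}.$$
Let $\Psi=\sup_t\sup_B|u_t-t|$. By equivariance and (\ref{holder}), we have $|u_t-t|\le\Psi+(2|\gamma|\delta)^{2/3}$ on $\gamma\bar B$. Since $|\Delta u_t|\le\delta^{2/3}$, the maximum principle gives $|u_t-t|\le\Psi+C\delta^{2/3}\Phi$ on $\tX\setminus\Gamma B$. The interior gradient estimate on a fixed ball around $o$ now gives
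$$\Psi\le C_n\varrho\,(\Psi+C_{n,\varrho}\,\delta^{2/3}),$$
with the first constant independent of $\varrho$. Choosing $\varrho$ with $C_n\varrho\le1/2$ proves (\ref{oscillation}).

\emph{Step 4: an upper bound for the energy.}
Put $\sE=\int_X\int_0^1|du_t|^2h_t\,dt\,dV$. If $x\in\sF$ lies over $X\setminus K_n$, then $\ell\le Cr(x)$ on the chart centered at $x$. By (\ref{laplace}), (\ref{oscillation}), Lemma \ref{metrics}(2) and the interior gradient estimate,
$$|du_t(x)|\le C\min\big(1,(\delta r(x))^{2/3}\big)+C_n\delta^{2/3}.$$
Over $K_n$ the same reasoning gives $|du_t|\le C_n\delta^{2/3}$. By (\ref{volume}), the integral of $\min(1,(\delta r)^{4/3})$ with respect to $\omega_P$ is at most $C\delta\int_0^1s^{-3/4}ds$. Thus $\sE\le C\delta+C_n\delta^{4/3}$, and
\begin{equation}\label{upper}
\limsup_{\epsilon\to0}\sE/\epsilon\le C\sqrt{V_n}.
\end{equation}

\emph{Step 5: the value of the energy.}
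Let $t_0$ be the midpoint of the interval $I_1$ belonging to the identity of $G$. Let $\epsilon\to0$ along a sequence for which $t_0$ tends to a limit $t_*$. Fix $x\in\tX$. Only finitely many $q_g(x)$ are nonzero, and $I_1\subset(\sigma^{-1}t_0,\sigma t_0)$. So by (\ref{cells}) there is $k$, independent of $\epsilon$, such that $v_t(x)=0$ for $t\le\sigma^{-k}t_0$ and $v_t(x)=1$ for $t\ge\sigma^kt_0$. The lengths of the cells tend to zero, and $u_t(x)-t\to0$ uniformly in $t$ by (\ref{oscillation}). Substituting $u=u_t(x)$, we get for every smooth $\phi$
$$\int_0^1\phi(u_t)(v_t-u_t)h_t\,dt\longrightarrow\int_{t_*}^1\phi(u)\,du-\int_0^1u\,\phi(u)\,du,$$
pointwise and boundedly on $X$. Now integrate (\ref{energy}) over $X$ and use (\ref{laplace}). The choice $\phi=1$ gives $t_*=1/2$. The choice $\phi(u)=u$ then gives
$$\sE/\epsilon\longrightarrow2V_n\Big(\frac38-\frac13\Big)=\frac{V_n}{12}.$$
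Together with (\ref{upper}) this bounds $V_n$, which contradicts Lemma \ref{metrics}(3).
\end{proof}

\section{The structure of pluriharmonic measured actions}
In this section norms are taken with respect to $\omega_P$. By Harnack's inequality in the charts, every positive pluriharmonic function $h$ on $\tX$ satisfies
\begin{equation}\label{harnack}
|dh|\le Ch,\qquad C^{-1}r^{-C}\le h/h(o)\le Cr^C\ \text{ on }\sF.
\end{equation}

\begin{lemma}\label{line}
For a pluriharmonic measured action, $I=\rr$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to exclude a finite $\inf I$. The function $\mu_x(I)$ is either identically infinite, or positive and pluriharmonic on $X$ and hence constant. Apply (\ref{energy}) to a nonincreasing $\phi$ with compact support. By (\ref{harnack}) the vector field and its divergence are bounded, so
$$\int_X\int_I\phi'(u_t)|du_t|^2h_t\,dt\,dV=0.$$
As $\phi$ is arbitrary, every $u_t$ is constant. Then $\Gamma$ preserves the distance to $\inf I$ and acts trivially, which is excluded by the definition.
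\end{proof}

We say that a pluriharmonic measured action has \textbf{rank at most one} if $\partial H_{ab}\wedge\partial H_{a'b'}=0$ for all $a,b,a',b'$.

\begin{prop}\label{rank}
If some pluriharmonic measured action factors through $G$, then one of rank at most one does.
\end{prop}
\begin{proof}
We will apply Lemma \ref{limit} to a suitable sequence of cells of the given action.

\emph{Step 1: an almost invariant interval.}
For every $\eta>0$ there is an interval $W=J_a\cup\dots\cup J_b$ with
\begin{equation}\label{folner}
m_a+m_b\le\eta|W|.
\end{equation}
Otherwise $|J_{-k}\cup\dots\cup J_k|\le2\eta^{-1}\max(m_k,m_{-k})$ for all $k$. Normalizing the longer of $J_k$ and $J_{-k}$, we would get a limit whose interval has a finite endpoint, contrary to Lemma \ref{line}.

Let $\eta$ be small, and take $W$ minimal with property (\ref{folner}). Call a cell of $W$ large if its length exceeds $\eta|W|/4$. The cells strictly between $J_a$ and $J_b$ which are not large have total length less than $|W|/2$, since otherwise the interval spanned by them would satisfy (\ref{folner}). So the large cells have total length at least $(\frac12-\eta)|W|$. Also, the cells within $j$ steps of an end of $W$ have total length at most $C_j\eta|W|$.

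\emph{Step 2: a cutoff function.}
Put
$$\zeta_t(x)=\sum_\gamma q(\gamma^{-1}x)\,\mathbf{1}_W(\gamma^{-1}t),\qquad v=\int_\rr\zeta_th_t\,dt.$$
Then $v$ is a positive smooth function on $X$. On $\sF$ only a fixed finite set of $\gamma$ contributes. So the derivatives of $\zeta_t$ vanish on $\sF$, except for $t$ in a set of length at most $C\eta|W|$. By (\ref{harnack}),
$$|\Delta v|+\int_\rr|d\zeta_t|\,h_t\,dt\le Cr^C\eta\,v.$$
Take $R=\eta^{-c}$, with $c>0$ so small that the right side is at most $Cv/R$ on $\{r\le2R\}$. Integrating $\chi_R^2\Delta\log v$ by parts gives $\int_X\chi_R^2|d\log v|^2dV\le C/R$. Hence $\xi_t=\chi_R\zeta_t/v$ satisfies
\begin{equation}\label{cutoff}
\int_X\int_\rr|d\xi_t|\,h_t\,dt\,dV\le C\eta^{c/2}.
\end{equation}

\emph{Step 3: integration by parts.}
Choose a smooth nonincreasing function $\phi$ with compact support in $[0,\infty)$, such that $-\phi'(s)\ge s^{-3}$ for $\eta^3|W|\le s\le|W|/\eta$, and $\int_0^\infty s\,\phi(s)\,ds\le C\log(1/\eta)$. Define
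$$\Omega_t=\frac{dh_t\wedge d^ch_t}{h_t}=dd^c(h_t\log h_t),\qquad\beta_t=\int_t^\infty\phi(H_{tt'})\,d^cH_{tt'}\,h_{t'}\,dt'.$$
By (\ref{harnack}), $|\Omega_t|\le Ch_t$ and $|\beta_t|\le C\log(1/\eta)$. The computation which proved (\ref{energy}) shows that
$$(d\beta_t)^{1,1}=\tfrac12\int_t^\infty\phi'(H_{tt'})\,dH_{tt'}\wedge d^cH_{tt'}\,h_{t'}\,dt'.$$
The $3$-form $\int_\rr\xi_t\,\Omega_t\wedge\beta_t\,dt$ is $\Gamma$-invariant and has compact support in $X$, and $\Omega_t$ is closed. So Stokes' formula and (\ref{cutoff}) give
\begin{equation}\label{stokes}
\int_X\iint_{t<t'}\xi_t\,|\phi'(H_{tt'})|\,h_{t'}\,\Omega_t\wedge dH_{tt'}\wedge d^cH_{tt'}\,dt\,dt'\le C\eta^{c/2}\log(1/\eta).
\end{equation}
The integrand is nonnegative, and the right side tends to zero with $\eta$.

\emph{Step 4: the limit.}
Fix a small ball $B$ around $o$, and put
$$e(t)=\int_{t+\eta^2|W|}^{t+|W|}\int_B|\partial h_t\wedge\partial H_{tt'}|^2\,dV\,\frac{dt'}{(t'-t)^3}.$$
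This quantity is unchanged by affine changes of coordinate. On $B$, the densities are comparable to $1$ and $H_{tt'}$ is comparable to $t'-t$. Moreover $\xi_t\ge c/|W|$ on $B$ for $t$ in the interval $W'$ obtained from $W$ by deleting a fixed number of cells at each end. So (\ref{stokes}) implies $\int_{W'}e(t)\,dt=o(|W|)$ as $\eta\to0$.

Fix a large integer $j$. For small $\eta$, the large cells more than $2j$ steps away from the ends of $W$ have total length at least $|W|/3$. Therefore, if $\eta<1/j$ is small enough, one of them, say $J_k$, satisfies
$$\sum_{|l-k|\le j}\int_{J_l}e(t)\,dt\le m_k/j.$$
Normalize $J_k$ to be $[0,1]$. Then $\eta^2|W|$ becomes at most $4\eta$. Let $j\to\infty$ and apply Lemma \ref{limit}. The functions $H_{tt'}$ converge locally uniformly, and the densities converge weakly in $t$. So in the limit $\int_a^b\partial h_t\wedge\partial H_{tt'}\,dt=0$ on $B$ whenever $a<b\le t'$. Subtracting two values of $t'$, we find $\partial H_{ab}\wedge\partial H_{a'b'}=0$ on $B$ for $a<b\le a'<b'$. By bilinearity and analytic continuation, the limit has rank at most one.
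\end{proof}

Now take a pluriharmonic measured action of rank at most one. If every $H_{ab}$ is constant, then $\Gamma$ preserves Lebesgue measure and acts by translations. Otherwise some $H_{ab}$ with $a<b$ is the real part of a nonconstant holomorphic function $f$ on $\tX$. By Stein's theorem on complex bases \cite{st}, there are a Riemann surface $\Sigma$ and a holomorphic surjection $\pi:\tX\to\Sigma$ with the following property: a holomorphic map $g$ from $\tX$ to a Riemann surface factors through $\pi$ if and only if $dg\wedge df=0$.

Since $\operatorname{Re}f>0$, the universal cover of $\Sigma$ is the disc $\dd$. The lift of $\pi$ to $\dd$ factors through $\pi$, so $\Sigma=\dd$. The group $\Gamma$ permutes the functions $H_{ab}$. Hence $\pi$ is equivariant for a homomorphism $\rho:\Gamma\to PSL(2,\rr)$. All the $H_{ab}$ descend to harmonic functions on $\dd$, and we write $\mu_z$ for the measure at $z\in\dd$. The pullback
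$$\Theta=-dd^c\log(1-|\pi|^2)$$
of the hyperbolic area form descends to $X$. By the Schwarz lemma in the charts, $0\le\Theta\le C\omega_P$.

\begin{lemma}\label{image}
The group $\rho(\Gamma)$ is either a lattice or dense in $PSL(2,\rr)$.
\end{lemma}
\begin{proof}
If $\rho(\Gamma)$ fixes a boundary point, use the upper half plane with that point at infinity. Then $d^c\log\operatorname{Im}\pi$ is a bounded form on $X$ with differential $-\Theta$. This gives $\int_X\Theta\wedge\omega_P=0$, which is absurd. If $\rho(\Gamma)$ fixes a point of $\dd$, or preserves a geodesic, or is discrete of infinite covolume, then $\dd$ has a nonconstant bounded invariant subharmonic function. In the last case we use that $\Gamma$ is finitely generated. The pullback would be a nonconstant bounded subharmonic function on $X$. A nonelementary subgroup is discrete or dense, so the lemma follows.
\end{proof}

\begin{lemma}\label{dense}
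If $\rho(\Gamma)$ is dense, then $\Theta$ is exact on $X$.
\end{lemma}
\begin{proof}
For $g\in PSL(2,\rr)$ and $t\in\rr$, define a continuous function $Z(g,t)$ on $\dd\times\rr$ by
$$Z(g,t)(z,y)=H_{tt'}(gz),\qquad\text{where }t'\text{ is determined by }H_{tt'}(g0)=y.$$
The map $Z$ is continuous for locally uniform convergence, and $Z(\rho(\gamma)g,\gamma t)=Z(g,t)$. Let $U(1)$ be the stabilizer of $0\in\dd$. The abelian group $U(1)\times\rr$ acts on the continuous functions $F$ which vanish at $y=0$ by
$$((k,s)F)(z,y)=F(kz,y+s)-F(kz,s).$$
We have $Z(gk,t)=(k,0)Z(g,t)$, and $\sT=Z(U(1)\times\rr)$ is a single orbit.

The elliptic elements form an open set, so $\Gamma$ is generated by the $\gamma$ for which $\rho(\gamma)$ has a fixed point in $\dd$. One of them, $\gamma_0$, acts nontrivially on $\rr$, and we may assume that $\rho(\gamma_0)$ fixes $0\in\dd$. It preserves $\mu_0$, so it is a nontrivial translation with respect to this measure. Hence the stabilizer of a point of $\sT$ contains an element $(k,s)$ with $s\ne0$. Thus $\sT$ is compact, and we identify it with a quotient group of $U(1)\times\rr$. We have $Z(g,t)\in\sT$ for $g\in\rho(\Gamma)$, and by density for all $g$.

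The group $U(1)$ acts nontrivially on $\sT$, because a rotation invariant harmonic function is constant. So there is a character $\lambda$ of $\sT$ which is nontrivial on $U(1)$. The bundle $(\tX\times\rr)/\Gamma\to X$ has contractible fibers, so there is a continuous equivariant map $t:\tX\to\rr$. Then $(x,g)\mapsto\lambda(Z(g,t(x)))$ is a map from the circle bundle
$$\{(x,g)\in\tX\times PSL(2,\rr)\;|\;g0=\pi(x)\}/\Gamma\longrightarrow X$$
to the circle, of nonzero degree on the fibers. The real Euler class of this bundle therefore vanishes, and it is a nonzero multiple of $[\Theta]$.
\end{proof}

\begin{lemma}\label{big}
If $\Theta$ is exact on $X$ and the closure of $\rho(\Gamma)$ is cocompact, then $D$ is big.
\end{lemma}
\begin{proof}
The form $\Theta$ has finite mass. By the Skoda--El Mir theorem its extension by zero is a closed positive current on $Y$. Its class vanishes on $X$, so it lies in the span of the $D_i$, and
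$$\Theta=\sum\tau_i[D_i]+dd^c\psi$$
with $\tau_i\in\rr$ and $\psi$ smooth on $X$. Take a positive integer $k\ge\max\tau_i$. If $v$ is a local potential of $k[D]$, then $v$ and $v+\psi$ are plurisubharmonic. Hence
$$T=k[D]+dd^c\log(1+e^\psi)=dd^c\log(e^v+e^{v+\psi})$$
is a closed positive current in the class of $kD$. On $X$ it is a combination of $\Theta$ and $d\psi\wedge d^c\psi$ with positive coefficients. If $\partial\psi\wedge d\pi$ is not identically zero, then $\int_XT^2>0$. By \cite[Theorem 1.2]{b}, the volume of a line bundle is at least the mass of the absolutely continuous part of any closed positive current in its class. So $D$ is big.

If $\partial\psi\wedge d\pi=0$, then $\psi+\log(1-|\pi|^2)$ is the real part of a holomorphic function which factors through $\pi$. So $\psi$ descends to a strictly subharmonic function on $\dd$, invariant under the closure of $\rho(\Gamma)$. It attains its maximum, which is impossible.
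\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $D$ is big, the sections of a multiple of $D$ give (3). Assume that $D$ is not big. By Theorem \ref{thm2} and Proposition \ref{rank}, some pluriharmonic measured action of rank at most one factors through $G$. If it is an action by translations, then (1) holds, since $G$ is finitely generated. Otherwise we have $\pi$ and $\rho$ as above. By Lemmas \ref{image}, \ref{dense} and \ref{big}, $Q=\rho(\Gamma)$ is a lattice. It remains to show that $b_1(X)>0$.

Suppose that $b_1(X)=0$. Then the surface underlying $\dd/Q$ is simply connected, so $Q$ is generated by elements of finite order. The kernel $N$ of $\rho$ preserves every $\mu_z$. In particular it acts by translations, through a homomorphism $\tau:N\to\rr$. If $\tau$ were zero, the action would factor through $Q$ and would be trivial, because $\Homeo_+(\rr)$ is torsion free. If $\rho(\gamma)$ has finite order, then $\gamma$ and $N$ preserve a common measure $\mu_z$, so their actions commute. Therefore $\tau$ is a nonzero element of $H^1(N,\rr)^Q$. In the exact sequence
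$$0=H^1(\Gamma,\rr)\to H^1(N,\rr)^Q\to H^2(Q,\rr)\to H^2(\Gamma,\rr)$$
the last map is thus not injective. This forces $Q$ to be cocompact, and the class of the area form of $\dd/Q$ to vanish on $X$. Lemma \ref{big} now says that $D$ is big, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $b_1(X)>0$, there is an action by translations. The converse is clear if $\dim X\le1$. In general, let $S'$ be a general two dimensional linear section of $X'$, and let $X_0=S'\cap X$. By the Lefschetz theorem for smooth quasi-projective varieties \cite{gmac}, $\pi_1(X_0)\cong\pi_1(X)$. The set $S'\setminus X_0$ is finite, so regular functions on $X_0$ extend to the normalization of $S'$. This is proper over a point or a curve, so any two regular functions on it are algebraically dependent. Now apply Theorem \ref{thm1} to $X_0$ and to the image of its fundamental group in $\Homeo_+(\rr)$.
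\end{proof}

\section{Applications and conjectures}
Theorem \ref{thm1} can be read in two directions. In the first, the fundamental group alone produces functions.

\begin{cor}
Let $X$ be a smooth quasi-projective surface whose fundamental group is nontrivial, left-orderable and has finite abelianization. Then $X$ admits a birational morphism to an affine surface.
\end{cor}
Indeed $D$ is big, so the sections of a multiple of $D$ define a birational map, and they are regular functions on $X$. The hypothesis on the group holds for the cone in the introduction. It also holds for the mapping class group of a surface of genus at least three with one boundary component, which is perfect and left-orderable \cite{sw}.

In the second direction, the absence of functions rules out actions. Let $Y$ be a smooth projective surface with $b_1(Y)=0$, and let $C\subset Y$ be a curve, with arbitrary singularities. Suppose that its components are linearly independent in homology and have a negative semidefinite intersection matrix. Then $b_1(Y\setminus C)=0$ and $C$ is not big, so every homomorphism from $\pi_1(Y\setminus C)$ to $\Homeo_+(\rr)$ is trivial. Here are two more examples.

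\begin{cor}
Let $\Gamma$ be a torsion free lattice in $PU(m,1)$ with $m\ge2$, or a torsion free subgroup of finite index in the mapping class group $\Mod_g$ of a closed surface of genus $g\ge3$. Then $\Gamma$ has a nontrivial homomorphism to $\Homeo_+(\rr)$ if and only if $b_1(\Gamma)>0$.
\end{cor}
\begin{proof}
The ball quotient has a projective compactification by finitely many points \cite{mok}. The quotient of Teichm\"uller space by $\Gamma$ is smooth, and it is finite over the moduli space of curves. The normalization of the Satake compactification in its function field has boundary of codimension two. In both cases Corollary \ref{cor1} applies.
\end{proof}
For instance, the fundamental group of a fake projective plane has no nontrivial action on the line by increasing homeomorphisms. For $g\ge3$, a finite index subgroup of $\Mod_g$ which acts faithfully on the line, as in Farb's question \cite[\S6.2]{f}, would give a counterexample to Ivanov's conjecture on first Betti numbers \cite{i}.

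We have not proved the analogue of Theorem \ref{thm1} in higher dimension. There our argument shows that the boundary is big on a general surface section, and the functions so obtained need not extend to $X$. We conjecture that the theorem nevertheless holds, word for word, for smooth quasi-projective varieties of every dimension.

\end{document}
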